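\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\bS}{\mathbb S}
\newcommand{\fh}{\mathfrak h}
\newcommand{\br}{\bar\rho}
\newcommand{\dd}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator*{\esssup}{ess\,sup}
\allowdisplaybreaks

\title{Quasi-static limit for the Boltzmann equation in a moving domain}
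\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the reversible thermodynamics of an ideal gas from the three-dimensional Boltzmann equation with hard spheres or cutoff hard potentials. The shape of the vessel, an external potential and the wall temperature change slowly, by amounts of order one, and insulated stages may alternate with stages of thermal contact. We construct renormalized solutions satisfying the natural balance laws, and show that every such solution that starts near equilibrium follows the instantaneous Gibbs state. The relative entropy error is at most of the order of the inverse duration of the process. This yields the adiabatic law, the Clausius equality and the Carnot efficiency, with error bounds and with no assumption on regularity or large velocities. At small Knudsen number we also identify the motion of the gas in an insulated vessel, which obeys the Euler or Navier-Stokes equations with time-dependent density and temperature. The proofs use the relative entropy method.
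\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns a rarefied gas in a vessel that is slowly deformed, heated and cooled. Let $F=F(t,x,v)$ be the distribution of molecules with position $x\in\Omega(t)\subset\R^3$ and velocity $v\in\R^3$ at time $t\in[0,T]$. When time is measured on the scale of the deformation, $F$ solves
\begin{equation}\label{eq}
\cT F:=\e\pa_tF+v\cdot\nabla F-\nabla\Phi\cdot\nabla_vF=\frac1\kappa\,\cC(F),\qquad F|_{t=0}=F_0 .
\end{equation}
Here $\e\in(0,1]$ is the ratio of the wall speed to the thermal speed, $\kappa>0$ is the Knudsen number, and $\Phi\in C_c^\infty([0,T]\times\R^3)$ is a given potential. The collision operator is
\[
\cC(F)=\cC^+(F)-\cC^-(F)=\int_{\R^3\times S^2}B\,(F'F'_*-FF_*)\,dv_*d\omega ,
\]
where $F_*,F',F'_*$ are the values of $F$ at $v_*$ and at $v',v'_*=(v+v_*)/2\pm|v-v_*|\omega/2$. We take
\[
B=|v-v_*|^\lambda\, b\Big(\omega\cdot\frac{v-v_*}{|v-v_*|}\Big),\qquad 0\le\lambda\le1,
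\]
with $b$ bounded between two positive constants. Hard spheres correspond to $\lambda=1$ and constant $b$.

Classical thermodynamics postulates that a slow enough process passes through equilibrium states and produces no entropy. The $H$-theorem gives only the sign of the entropy production. Nor does the postulate follow from convergence to equilibrium in a fixed vessel, since the process lasts a time $T/\e$ in the original units and errors accumulate. Our purpose is to prove the postulate for \eqref{eq}.

\subsection{Boundary conditions}
Let $\Omega(t)=X(t,\Omega_0)$, where $\Omega_0$ is a bounded connected open set with smooth boundary and $X(t,\cdot)$ is a smooth family of diffeomorphisms of $\R^3$, equal to the identity outside a ball. Define $U$ by $U(t,X)=\pa_tX$, so that the wall has velocity $\e U$. With $n$ the outward unit normal, set
\[
v_n:=(v-\e U)\cdot n,\qquad \cR v:=v-2v_nn .
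\]
We write $\gamma_\pm F$ for the restrictions of the trace $\gamma F$ to $\{\pm v_n>0\}$, and impose Maxwell's condition in the frame of the wall:
\begin{equation}\label{bc}
\gamma_-F=(1-\alpha)\,\gamma_+F\circ\cR+\alpha jM_b,\qquad j:=\int_{v_n>0}\gamma_+F\,v_n\,dv,\qquad M_b:=\frac{e^{-|v-\e U|^2/(2\theta)}}{2\pi\theta^2}.
\end{equation}
The interval $[0,T]$ is divided into finitely many closed intervals $[t_{i-1},t_i]$, called \emph{stages}. The temperature $\theta=\theta(t)>0$ is continuous on $[0,T]$ and smooth on each stage. The accommodation coefficient $\alpha=\alpha(t,x)\in[0,1]$ is smooth on each stage and may jump between stages. Where $\alpha=0$ the wall is insulating, and $\theta$ does not enter \eqref{bc}.

\subsection{Formal quasi-static limit}
We normalize the total mass to one, and $\iint$ denotes integration over $\Omega(t)\times\R^3$. The Gibbs state at time $t$ is
\[
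M:=\frac1Z\exp\Big(-\frac{|v|^2/2+\Phi}{\theta}\Big),\qquad \br:=\int_{\R^3}M\,dv,
\]
where $Z=Z(t)$ is chosen so that $\iint M=1$. Its energy, its entropy, and the work done on it by the potential and against the pressure $\br\theta$ are
\[
\bar E:=\iint\Big(\frac{|v|^2}2+\Phi\Big)M,\quad S:=-\iint M\log M,\quad
\bar W(t):=\int_0^t\Big(\int_{\Omega}\br\,\pa_t\Phi\,dx-\int_{\pa\Omega}\br\theta\,U\cdot n\,d\sigma\Big)ds .
\]
Differentiating $Z$ and $S=\bar E/\theta+\log Z$ gives
\begin{equation}\label{gibbs}
(\log Z)'=\frac{\theta'}{\theta^2}\bar E-\frac{\bar W'}\theta,\qquad \theta S'=\bar E'-\bar W' .
\end{equation}
If $F$ stays close to $M$, the gas therefore receives heat at the rate $\theta S'$. This leads to the following hypothesis on the process.
\begin{itemize}
\item[{\bf (H)}] Each stage is either \emph{diathermal}, meaning that $\int_{\pa\Omega(t)}\alpha\,d\sigma>0$ for all $t$ in the stage, or \emph{adiabatic}, meaning that $\alpha\equiv0$ and $S$ is constant.
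\end{itemize}
For fixed $\Omega$ and $\Phi$, the entropy $S$ increases strictly from $-\infty$ to $\infty$ with $\theta$. On an insulated stage, {\bf (H)} thus defines $\theta(t)$ as the temperature predicted by thermodynamics. If $\Phi=0$, it says that $\theta V^{2/3}$ is constant, where $V:=|\Omega(t)|$. This is Poisson's law $pV^{5/3}=\mathrm{const}$. The continuity of $\theta$ means that the gas is put in contact only with a reservoir at its predicted temperature.

We fix some notation. We write $[a]_s^t=a(t)-a(s)$, $\rho=\int F\,dv$, and
\[
H(F|G):=\iint G\,h(F/G),\qquad h(z):=z\log z-z+1\ge(\sqrt z-1)^2 .
\]
The entropy production in the gas and the Darroz\`es-Guiraud information \cite{DG} at the wall are
\begin{gather*}
D:=\frac14\int B\,(F'F'_*-FF_*)\log\frac{F'F'_*}{FF_*}\,dvdv_*d\omega,\qquad \cD:=\int_{\Omega(t)}D\,dx,\\
\cE:=\int_{\pa\Omega(t)}\alpha\int_{v_n>0}\gamma_+F\log\frac{\gamma_+F}{jM_b}\,v_n\,dvd\sigma,\qquad
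N(t):=\int_0^t\Big(\frac{\cD}{\e\kappa}+\frac\cE\e\Big)ds .
\end{gather*}
Except in Section \ref{sec:ex}, the constants $C$ depend only on $B$ and on the smooth data of the problem, and not on $\e$, $\kappa$ or $F$.

\subsection{Main results}
We use renormalized solutions with a defect measure, as in \cite{LM}. Let $m(t)$ be a weakly measurable, essentially bounded family of measures on $\overline{\Omega(t)}$ with values in the nonnegative symmetric matrices, and let $|m|$ be the total mass of its trace. For a vector field $w(t,x)$, set
\[
\cA[w](s,t):=\e\Big[\iint F\,v\cdot w\Big]_s^t-\int_s^t\Big(\iint F\,\cT(v\cdot w)+\int\nabla w:dm\Big)d\tau .
\]
This is the force exerted by the wall, tested against $w$. The energy of the gas, and the work and heat it receives, are
\begin{gather*}
E(t):=\iint\Big(\frac{|v|^2}2+\Phi\Big)F+\frac{|m|}2,\qquad
W(t):=\cA[U](0,t)+\int_0^t\!\int_\Omega\rho\,\pa_t\Phi\,dxds,\\
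Q(t):=E(t)-E_0-W(t),
\end{gather*}
where $E_0$ is the energy of $F_0$. We abbreviate $\int_0^t dQ/\theta:=Q(t)/\theta(t)+\int_0^tQ\theta'\theta^{-2}ds$, and likewise for $W$.

\begin{definition}\label{def}
A pair $(F,m)$ is a renormalized solution of \eqref{eq}--\eqref{bc} if the following hold for all $0\le s<t\le T$.
\begin{itemize}
\item[(i)] $F\ge0$, extended by zero, belongs to $C([0,T];L^1(\R^6))$, $F(0)=F_0$, and $\iint F(1+|v|^2+|\log F|)$ is bounded in time.
\item[(ii)] $\cC^\pm(F)/(1+F)$ are integrable on bounded sets. There is a trace $\gamma F$ satisfying \eqref{bc} such that, with $z=F/G$,
\begin{equation}\label{green}
\begin{aligned}
&\e\Big[\iint G\varphi\beta(z)\Big]_s^t+\int_s^t\!\int_{\pa\Omega\times\R^3}G\varphi\,\beta(\gamma z)\,v_n\\
&\qquad=\int_s^t\!\iint\Big(G\beta(z)\cT\varphi+G\varphi\,(\beta(z)-z\beta'(z))\,\cT\log G+\frac1\kappa\varphi\beta'(z)\cC(F)\Big)
\end{aligned}
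\end{equation}
for all smooth $G>0$, all smooth $\varphi$ with bounded support in $v$, and all $\beta\in C^1([0,\infty))$ such that $\beta$ and $(1+z)\beta'$ are bounded.
\item[(iii)] $\e[\iint F\psi]_s^t=\int_s^t\iint F\,\cT\psi$ for every smooth $\psi=\psi(t,x)$.
\item[(iv)] $\cA[w](s,t)=0$ for every smooth $w$ with $w\cdot n=0$ and $\alpha w=0$ on the wall.
\item[(v)] $Q$ is a.e.\ constant on every time interval on which $\alpha\equiv0$, and for a.e.\ $\tau\in[0,T]$
\begin{equation}\label{clausius}
\iint F\log F(\tau)+N(\tau)\le\iint F_0\log F_0-\int_0^\tau\frac{dQ}\theta .
\end{equation}
\end{itemize}
\end{definition}

\begin{remark}
A classical solution with fast decay in $v$ satisfies these conditions with $m=0$. For such a solution, $-\e Q'$ is the outward flux of $|v-\e U|^2/2$ through the wall, and \eqref{clausius} follows from the $H$-theorem. The computation is given in Lemma \ref{L:app2}.
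\end{remark}

\begin{theorem}\label{T:ex}
Let $\e\in(0,1]$ and $\kappa>0$. Suppose that $F_0\ge0$ has mass one and that $\iint F_0(|v|^2+|\log F_0|)<\infty$. Then \eqref{eq}--\eqref{bc} has a renormalized solution on $[0,T]$.
\end{theorem}

Renormalized solutions were introduced by DiPerna and Lions \cite{DL,DL2}. Fixed bounded domains were treated in \cite{Ham,AC}, and Mischler \cite{Mis} obtained Maxwell's condition as an equality. A moving wall was studied near a Maxwellian, in one space dimension, in \cite{CDL}. Theorem \ref{T:ex} adapts the arguments of \cite{DL,Lio,Mis} to a moving domain. We prove it because we need the balance laws (iii)--(v).

Our main result is the quasi-static limit. Set
\[
\cH(t):=H(F(t)|M(t))+\frac{|m|(t)}{2\theta(t)},\qquad H_0:=H(F_0|M(0)),\qquad \delta:=\e\Big(\kappa+\frac1\kappa\Big).
\]

\begin{theorem}\label{T:main}
Assume {\bf (H)}. There are $\delta_0,C>0$ such that, if $\delta\le\delta_0$, every renormalized solution of mass one satisfies
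\[
\sup_{[0,T]}H(F|M)+\esssup_{[0,T]}|m|+N(T)\le C(H_0+\delta).
\]
\end{theorem}

\begin{remark}
For fixed $\kappa$ the error is $O(H_0+\e)$. The Knudsen number may also tend to $0$ or to $\infty$. The numbers $\e\kappa$ and $\e/\kappa$ compare the mean free time and the heat conduction time, respectively, with the duration of the process. Convergence requires $H_0\to0$: we do not treat an initial layer.
\end{remark}

\begin{corollary}\label{cor}
In the setting of Theorem \ref{T:main}, suppose that $\delta_*:=H_0+\delta\le1$.
\begin{itemize}
\item[(i)] {\rm(Work, heat and the Clausius equality)} For all $t$ we have $\|F(t)-M(t)\|_{L^1}+|W(t)-\bar W(t)|\le C\sqrt{\delta_*}$, and for a.e.\ $t$
\[
|E(t)-\bar E(t)|+\Big|Q(t)-\int_0^t\theta S'\,ds\Big|+\Big|\int_0^t\frac{dQ}\theta-[S]_0^t\Big|\le C\sqrt{\delta_*}.
\]
\item[(ii)] {\rm(Minimal work)} If $\theta$ is constant, then $-\theta H_0\le W(t)-[-\theta\log Z]_0^t\le C\delta_*$ for all $t$.
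\item[(iii)] {\rm(Carnot efficiency)} Consider a cycle of four stages: diathermal at temperature $\theta_h$ with a net increase of $S$, adiabatic, diathermal at temperature $\theta_c<\theta_h$, and adiabatic, with $M(T)=M(0)$. Let $Q_h$ be the heat taken from the hot reservoir, that is, the value of $Q$ on the second stage. For small $\delta_*$,
\[
\Big|\frac{-W(T)}{Q_h}-\Big(1-\frac{\theta_c}{\theta_h}\Big)\Big|\le C\sqrt{\delta_*}.
\]
\end{itemize}
\end{corollary}

Quasi-static transformations have been derived for other dynamics. In \cite{BGJL,Olla,OS} they are obtained by slowing down a macroscopic diffusion equation, which in \cite{Olla,OS} is the hydrodynamic limit of a chain of oscillators. De Masi and Olla \cite{DO} take the limit directly for one-dimensional stochastic systems, and Abou Salem and Fr\"ohlich \cite{AF} treat isothermal processes of a quantum system coupled to a reservoir. We know of no earlier derivation for the spatially inhomogeneous nonlinear Boltzmann equation, even for smooth solutions.

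Our last theorem describes the velocity of the gas, which is of order $\e$, in an insulated vessel. For a field $w(t,x)$, write $D_t:=\pa_t+w\cdot\nabla$, let $\bS$ be the traceless symmetric part of $\nabla w$, and set
\[
M_w(t,x,v):=M(t,x,v-\e w).
\]
Let $\Phi=0$ and $\alpha=0$, and let $\theta V^{2/3}$ be constant. Then $\br=1/V$, and the limiting system is
\begin{equation}\label{fluid}
\br D_tw+\nabla\pi=2\mu\,\nabla\cdot\bS,\qquad\nabla\cdot w=\frac{V'}V\quad\text{in }\Omega(t),\qquad w\cdot n=U\cdot n\quad\text{on }\pa\Omega(t).
\end{equation}

\begin{theorem}\label{T:fluid}
In this setting, the following hold for all renormalized solutions of mass one.
\begin{itemize}
\item[(i)] If $(w,\pi)$ is a smooth solution of \eqref{fluid} on $[0,T]$ with $\mu=0$, then for all $\e\in(0,1]$ and $\kappa>0$,
\[
\sup_{[0,T]}H(F|M_w)\le C\big(H(F_0|M_w(0))+\e\kappa+\e^4\big).
\]
\item[(ii)] Let $\kappa=\e$ and $\mu=\mu_1\theta(t)^{1-\lambda/2}$, with $\mu_1$ given by \eqref{mu}. Let $(w,\pi)$ be a smooth solution of \eqref{fluid} on $[0,T]$ with $(\bS n)\times n=0$ on the wall. If $H(F_0|M_w(0))=o(\e^2)$ as $\e\to0$, then $\sup_{[0,T]}H(F|M_w)=o(\e^2)$.
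\end{itemize}
\end{theorem}

\begin{remark}
By \eqref{mom} below, $H(F|M_w)=o(\e^2)$ implies $\e^{-1}\int vF\,dv\to\br w$ in $L^1$. In case (i), the potential flow $w=\nabla\psi$, with $\nabla\cdot\nabla\psi=V'/V$ and $\pa_n\psi=U\cdot n$, is a solution on all of $[0,T]$. With \eqref{ell}, it gives $H(F|M)\le C(H_0+\e\kappa+\e^2)$. Poisson's law therefore holds uniformly as $\kappa\to0$.
\end{remark}

The known fluid limits of three-dimensional renormalized solutions concern small fluctuations around one fixed Maxwellian, see \cite{BGL,LM,SR,GSR} and, for bounded domains, \cite{BGP,JM}. Changes of order one in density and temperature have been reached for smooth solutions \cite{Caf}. For weak solutions the obstacle is the heat flux, a cubic moment that the entropy does not control; see \cite{SRb}, and \cite{Alv} for a recent conditional result on the BGK model. In our theorems the density and temperature change by order one, but the temperature is uniform in space, so this moment is absent from the relative entropy identity. We do not address the compressible Euler limit.

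We use the relative entropy method of Dafermos \cite{Daf} and Yau \cite{Yau}. The stress error is absorbed by the entropy dissipation, and specular reflection is paired with a kinematic condition on the test field, as in \cite{SR,BGP} and, for a kinetic-fluid system, \cite{CJ}. These arguments leave a term that is linear in the temperature fluctuation and has a coefficient of order one. It appears because heat must be conducted to keep the temperature uniform, and a direct bound on it is only $\sqrt{\cH}$. We show that, after integration in time, it is bounded by $\cH$ itself plus terms controlled by the dissipation. To do so we test the renormalized equation with a truncated heat flux, directed along the heat current that the process requires. Test functions of this type were used for the linearized equation in \cite{EGKM}.

Section \ref{sec:qs} proves Theorem \ref{T:main} and Corollary \ref{cor}, Section \ref{sec:fl} proves Theorem \ref{T:fluid}, and Section \ref{sec:ex} proves Theorem \ref{T:ex}.

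\section{Quasi-static limit: From kinetic theory to thermodynamics}\label{sec:qs}

\subsection{Entropy dissipation estimates}
Here $(t,x)$ is fixed. Let $\cM$ be a Maxwellian with mean velocity $u$, whose density and temperature $\theta$ lie in a fixed compact subset of $(0,\infty)$. Set
\[
\xi:=\frac{v-u}{\sqrt\theta},\qquad z:=\frac F\cM,\qquad g:=\sqrt z-1,\qquad r:=\sqrt{z'z'_*}-\sqrt{zz_*},\qquad \fh:=\int\cM h(z)\,dv .
\]
Let $\|\cdot\|$ be the norm of $L^2(\cM dv)$ and $\Pi$ the orthogonal projection onto the span of $1,\xi,|\xi|^2$. We write $\langle\cdot\rangle$ for the standard Gaussian average in $\xi$, and
\[
\dd{\psi}:=\int B\cM\cM_*\psi\,dvdv_*d\omega,\qquad\Delta\varphi:=\varphi'+\varphi'_*-\varphi-\varphi_* .
\]
We have $\|g\|^2\le\fh$. Also $\dd{r^2}\le D$, because $(x-y)\log(x/y)\ge4(\sqrt x-\sqrt y)^2$. In Sections \ref{sec:qs} and \ref{sec:fl} we use the renormalization
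\begin{equation}\label{beta}
\beta(z):=\frac{2(z-1)}{z+1},\qquad\text{for which}\quad|z-1-\beta(z)|=\frac{(z-1)^2}{z+1}\le2h(z).
\end{equation}
The next lemma is a pointwise form of estimates from \cite{SR,SRb,GSR}.

\begin{lemma}\label{L:pt}
Suppose that $\fh$ and $D$ are finite.
\begin{itemize}
\item[(i)] $\mathfrak g:=\int\cM g^2(1+|\xi|^2)\,dv\le C(\fh+\min\{1,D^{3/4}\})$.
\item[(ii)] If $\Pi\psi=0$ and $|\psi|\le1+|\xi|^2$, then $|\int F\psi\,dv|\le C(\fh+\sqrt D)$.
\item[(iii)] If $|\varphi|\le1$, then
\[
\Big|\int\varphi\beta'(z)\cC(F)\,dv+\frac12\dd{r\Delta\varphi}\Big|\le C\big(D+\sqrt{D\mathfrak g}\big).
\]
In particular, $|\int\varphi\beta'(z)\cC(F)\,dv|\le C(D+\sqrt{D(1+\fh)})$.
\end{itemize}
\end{lemma}

\begin{proof}
The kernel $\tilde B=\min\{B,1\}$ is bounded below on $\{|\xi-\xi_*|\ge1\}$. For such kernels the linearized operator has a spectral gap \cite{BM}, that is,
\[
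\|g-\Pi g\|^2\le C\int\tilde B\cM\cM_*(\Delta g)^2\,dvdv_*d\omega .
\]
Since $\tilde B\le1$ and
\begin{equation}\label{rg}
\Delta g=r-g'g'_*+gg_*,
\end{equation}
it follows that $\|g-\Pi g\|\le C(\sqrt D+\fh)$.

(i) We claim that
\[
g^2|\xi|^2\le16h(z)+16\min\{g^2,1\}e^{|\xi|^2/16}.
\]
If $z\le4$, then $g^2\le1$ and the claim is clear. If $z>4$, then $1\le g^2\le z$, and we use Young's inequality $zy\le z\log z-z+e^y$ with $y=|\xi|^2/16$. The claim gives $\mathfrak g\le C(1+\fh)$, which proves (i) for $\fh\ge1$. For $\fh\le1$, use
$\min\{g^2,1\}\le2(\Pi g)^2+2|g-\Pi g|^{3/2}$.
The range of $\Pi$ is a finite-dimensional space of polynomials, and $\langle e^{|\xi|^2/4}\rangle<\infty$. H\"older's inequality thus gives
\[
\mathfrak g\le C\big(\fh+\|g-\Pi g\|^{3/2}\big)\le C\big(\fh+D^{3/4}\big).
\]

(ii) We have $\int F\psi=2\int\cM(g-\Pi g)\psi+\int\cM g^2\psi$. Apply the bound on $\|g-\Pi g\|$, part (i), and $\min\{1,D^{3/4}\}\le\sqrt D$.

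(iii) Since $z'z'_*-zz_*=r^2+2r\sqrt{zz_*}$,
\[
\int\varphi\beta'(z)\cC(F)\,dv=2\dd{r\varphi}+\dd{r^2\varphi\beta'(z)}+2\dd{r\varphi(\sqrt{zz_*}\beta'(z)-1)} .
\]
The collision symmetries give $2\dd{r\varphi}=-\frac12\dd{r\Delta\varphi}$, which is $O(\sqrt D)$. The second term is $O(D)$. As a function of $\sqrt z$, the quantity $\sqrt z\beta'(z)$ is bounded and Lipschitz, and equals $1$ at $z=1$. Hence $|\sqrt{zz_*}\beta'(z)-1|\le C(|g|+|g_*|)$, and the third term is $O(\sqrt{D\mathfrak g})$.
\end{proof}

\subsection{Relative entropy estimates}
Define the additive function of intervals
\[
R(s,t):=\cA[U/\theta](s,t)-\int_s^t\Big(\iint F\,\pa_t\log M+\frac{\theta'}{2\theta^2}|m|\Big)d\tau .
\]

\begin{lemma}\label{L:rel}
For all $t$,
\begin{equation}\label{Rth}
R(0,t)=\int_0^t\frac{dW}\theta-\int_0^t\frac{\theta'}{\theta^2}E\,ds+[\log Z]_0^t .
\end{equation}
For a.e.\ $t$, we have $\cH(t)+N(t)\le H_0+R(0,t)$.
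\end{lemma}

\begin{proof}
An integration by parts in time gives
\[
\int_0^t\frac{dW}\theta=\cA[U/\theta](0,t)+\int_0^t\frac1\theta\int_\Omega\rho\,\pa_t\Phi\,dxds .
\]
Moreover $-\pa_t\log M=\pa_t\Phi/\theta-\theta'\theta^{-2}(|v|^2/2+\Phi)+(\log Z)'$, and $F$ has mass one. This proves \eqref{Rth}. Next, $\cH=\iint F\log F+E/\theta+\log Z$, and the definition of $Q$ gives
\[
\int_0^t\frac{dQ}\theta=\frac{E(t)}{\theta(t)}-\frac{E_0}{\theta(0)}+\int_0^t\frac{\theta'}{\theta^2}E\,ds-\int_0^t\frac{dW}\theta .
\]
Inserting this in \eqref{clausius} yields the inequality.
\end{proof}

From now on we take $\cM=M_w$, so that $\xi=(v-\e w)/\sqrt\theta$. We set
\[
A(\xi):=\xi\otimes\xi-\frac{|\xi|^2}3I,\qquad\Theta(\xi):=\frac{|\xi|^2-3}2,\qquad
\ell_w:=\iint F\log\frac{M_w}M=\frac1\theta\iint F\Big(\e v\cdot w-\frac{\e^2}2|w|^2\Big).
\]

\begin{lemma}\label{L:R}
Let $[s,t]$ be contained in a stage. Let $w$ be smooth, with $\pa_t\br+\nabla\cdot(\br w)=0$ in the domain, and with $(w-U)\cdot n=0$ and $\alpha(w-U)=0$ on the wall. Put $f:=\theta'/\theta+\frac23\nabla\cdot w$. Then
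\begin{equation}\label{TM}
\cT\log M_w=\e\Big(A:\nabla w+f\Theta+\frac{\e}{\sqrt\theta}\,\xi\cdot D_tw\Big)
\end{equation}
and
\begin{equation}\label{Rw}
R(s,t)=[\ell_w]_s^t-\frac1\e\int_s^t\!\iint F\,\cT\log M_w-\int_s^t\Big(\frac1\theta\int\nabla w:dm+\frac{\theta'}{2\theta^2}|m|\Big)d\tau .
\end{equation}
\end{lemma}

\begin{proof}
With $c=v-\e w$ we have $\cT=\e D_t+c\cdot\nabla-\nabla\Phi\cdot\nabla_v$. Therefore
\[
\cT\log\br=-\e\nabla\cdot w-\frac{c\cdot\nabla\Phi}\theta,\qquad
\cT c=-\e^2D_tw-\e\,c\cdot\nabla w-\nabla\Phi .
\]
Apply these to $\log M_w=\log\br-\frac32\log(2\pi\theta)-|c|^2/(2\theta)$. The terms with $\nabla\Phi$ cancel, and \eqref{TM} follows.

By Definition \ref{def} (iv), $\cA[U/\theta]=\cA[w/\theta]$ on $[s,t]$. Definition \ref{def} (iii) with $\psi=\e|w|^2/(2\theta)$ then gives
\[
\cA[U/\theta](s,t)=[\ell_w]_s^t-\frac1\e\int_s^t\!\iint F\,\cT\log\frac{M_w}M-\int_s^t\frac1\theta\int\nabla w:dm\,d\tau .
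\]
Since $\cT\log M=\e\pa_t\log M$, this proves \eqref{Rw}.
\end{proof}

For a bounded field $y(x)$ and $a\in\R$, the variational formula for the entropy gives $a\iint F\xi\cdot y\le H(F|M_w)+a^2\|y\|_\infty^2/2$. Hence
\begin{equation}\label{mom}
\Big|\iint F\,\xi\cdot y\Big|\le\|y\|_\infty\sqrt{2H(F|M_w)} .
\end{equation}
Applying this with $M$ in place of $M_w$, we find
\begin{equation}\label{ell}
|\ell_w|\le C\e\sqrt{H(F|M)}+C\e^2,\qquad H(F|M_w)=H(F|M)-\ell_w\le2H(F|M)+C\e^2 .
\end{equation}

\subsection{Quasi-static limit}
We first construct the mass current and the heat current of the process.

\begin{lemma}\label{L:fields}
Assume {\bf (H)}. On each stage there are smooth fields $w,q$ and a smooth function $\eta(t)$ such that
\[
\nabla\cdot(\br w)=-\pa_t\br,\quad\nabla\cdot(\br q)=\br f\quad\text{in }\Omega(t),\qquad w=U,\quad\br q=\eta\alpha n\quad\text{on }\pa\Omega(t),
\]
where $f=\theta'/\theta+\frac23\nabla\cdot w$.
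\end{lemma}

\begin{proof}
Let $a$ and $y_b$ be smooth, with $\int_{\Omega(t)}a=\int_{\pa\Omega(t)}y_b\cdot n$. Then the problem $\nabla\cdot y=a$, $y|_{\pa\Omega(t)}=y_b$ has a solution that is smooth in $(t,x)$. Indeed, the Piola transform reduces it to the same problem on $\Omega_0$. There the Stokes system provides a linear solution operator, independent of $t$ and continuous on smooth data \cite[Chapter IV]{Gal}.

The compatibility condition for $\br w$ is $\frac d{dt}\int_{\Omega(t)}\br=0$, so $w$ exists. Next, $S=\int\br\log(\theta^{3/2}/\br)\,dx+\mathrm{const}$ and $D_t\log(\theta^{3/2}/\br)=\frac32f$. Thus $\int\br f\,dx=\frac23S'$. The compatibility condition for $\br q$ holds if we take $\eta=0$ on an adiabatic stage, and $\eta=\frac23S'/\int_{\pa\Omega}\alpha\,d\sigma$ on a diathermal stage.
\end{proof}

The following estimate is the main step.

\begin{lemma}\label{L:heat}
With these fields, for every $[s,t]$ contained in a stage,
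\[
\Big|\int_s^t\!\iint Ff\Theta\Big|\le C\e+C\int_s^t\Big(\cH+\sqrt\cD+\sqrt\cE+\frac{\cD+\sqrt{\cD(1+\cH)}}\kappa\Big)d\tau .
\]
\end{lemma}

\begin{proof}
Fix a radial function $\zeta\in C_c^\infty(\R^3)$ with
\[
\langle\xi_1^2\zeta\rangle=0,\qquad\langle\xi_1^2\zeta\Theta\rangle=\tfrac32=\langle\Theta^2\rangle .
\]
This is possible because the two linear functionals are independent. Set $\varphi:=\theta^{-1/2}(q\cdot\xi)\zeta(\xi)$. On the support of $\zeta$ we have $\cT\xi=-\nabla\Phi/\sqrt\theta+O(\e)$. Hence $\cT\varphi=\psi+O(\e)$, where
\[
\psi:=\zeta\,\xi\otimes\xi:\nabla q-\frac1\theta\nabla\Phi\cdot\nabla_\xi\big((q\cdot\xi)\zeta\big)
\]
is bounded and even in $\xi$. The Gaussian identities $\langle\nabla_\xi a\rangle=\langle\xi a\rangle$ and $\langle\Theta\nabla_\xi a\rangle=\langle(\Theta-1)\xi a\rangle$ give
\[
\langle\psi\rangle=0,\qquad\langle\Theta\psi\rangle=\frac32\Big(\nabla\cdot q-\frac{q\cdot\nabla\Phi}\theta\Big)=\frac3{2\br}\nabla\cdot(\br q)=\frac32f .
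\]
Thus $\Pi\psi=f\Theta$. By Lemma \ref{L:pt} (ii) and \eqref{beta},
\begin{equation}\label{h1}
\int Ff\Theta\,dv=\int M_w(z-1)\psi\,dv+O(\fh+\sqrt D)=\int M_w\beta(z)\cT\varphi\,dv+O(\e+\fh+\sqrt D).
\end{equation}
By \eqref{ell}, $\int\fh\,dx\le2\cH+C\e^2$.

We evaluate the last integral in \eqref{h1} by \eqref{green}, with $G=M_w$. The functions $\beta$ and $z\beta'$ are bounded, and $\cT\log M_w=O(\e)$ on the support of $\varphi$ by \eqref{TM}. So the terms at times $s,t$ and the term with $\cT\log M_w$ are $O(\e)$. By Lemma \ref{L:pt} (iii), the collision term is at most $C\kappa^{-1}\int_s^t(\cD+\sqrt{\cD(1+\cH)})\,d\tau$.

It remains to bound the wall term. On the wall $w=U$, so $\varphi v_n=\br^{-1}\eta\alpha(\xi\cdot n)^2\zeta$. This vanishes where $\alpha=0$, and $\int M_w\varphi v_n\,dv=0$. Where $\alpha>0$, the ratio $\bar z:=jM_b/M_w$ does not depend on $v$, and \eqref{bc} reads
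\[
\gamma_-z=(1-\alpha)\gamma_+z\circ\cR+\alpha\bar z .
\]
Since $\beta$ is monotone, $|\beta(\gamma_-z)-\beta(\bar z)|\le|\beta(\gamma_+z\circ\cR)-\beta(\bar z)|$. Since $\beta$ is Lipschitz in $\sqrt z$, we obtain
\begin{align*}
\Big|\int M_w\varphi\beta(\gamma z)v_n\,dv\Big|
&=\Big|\int M_w\varphi\,(\beta(\gamma z)-\beta(\bar z))\,v_n\,dv\Big|
\le C\alpha\int_{v_n>0}M_w\big|\sqrt{\gamma_+z}-\sqrt{\bar z}\big|\,v_n\,dv\\
&\le C\alpha\Big(\int_{v_n>0}\big(\sqrt{\gamma_+F}-\sqrt{jM_b}\big)^2v_n\,dv\Big)^{1/2}.
\end{align*}
The functions $\gamma_+F$ and $jM_b$ have the same flux, and $h(z)\ge(\sqrt z-1)^2$. The integral of the last expression over $\pa\Omega(t)$ is therefore at most $C\sqrt\cE$.
\end{proof}

\subsubsection{Proof of Theorem \ref{T:main}}
For $t>0$ let $Y(t):=\esssup_{[0,t]}\cH$, which is finite. By the continuity of $F$ in $L^1$ and Fatou's lemma, $H(F(s)|M(s))\le Y(t)$ for \emph{every} $s\le t$. Note also that $\e\le\delta/2$.

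Let $[s,t]$ be contained in a stage, and take $w$ from Lemma \ref{L:fields}. By Lemma \ref{L:R},
\begin{align*}
R(s,t)&=\Big([\ell_w]_s^t-\int_s^t\frac\e{\sqrt\theta}\iint F\xi\cdot D_tw\Big)-\int_s^t\Big(\frac1\theta\int\nabla w:dm+\frac{\theta'}{2\theta^2}|m|\Big)\\
&\quad-\int_s^t\!\iint FA:\nabla w-\int_s^t\!\iint Ff\Theta=:\sum_{i=1}^4K_i .
\end{align*}

\noindent$\diamond$ (Estimate for $K_1$): By \eqref{mom} and \eqref{ell}, $|K_1|\le C\e\sqrt{Y(t)}+C\e^2$.

\smallskip\noindent$\diamond$ (Estimate for $K_2$): Since $m$ is nonnegative, $|K_2|\le C\int_s^t|m|\le C\int_s^t\cH$.

\smallskip\noindent$\diamond$ (Estimate for $K_3$): Since $\Pi A=0$, Lemma \ref{L:pt} (ii) gives $|K_3|\le C\int_s^t(\cH+\e^2+\sqrt\cD)$.

\smallskip\noindent$\diamond$ (Estimate for $K_4$): This is Lemma \ref{L:heat}.

\smallskip
We now absorb the dissipation terms. For any fixed $C_1$, and $\delta_0$ small enough,
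\begin{gather*}
C_1\sqrt\cD\le\frac\cD{8\e\kappa}+C\e\kappa,\qquad
\frac{C_1}\kappa\sqrt{\cD(1+\cH)}\le\frac\cD{8\e\kappa}+\frac{C\e}\kappa(1+\cH),\\
\frac{C_1}\kappa\cD\le\frac\cD{4\e\kappa},\qquad C_1\sqrt\cE\le\frac\cE{2\e}+C\e .
\end{gather*}
Summing over the stages, we obtain for every $t$
\begin{equation}\label{Rest}
|R(0,t)|\le\frac12N(t)+\frac14Y(t)+C\delta+C\int_0^tY\,ds .
\end{equation}
By Lemma \ref{L:rel}, for a.e.\ $s\le t$,
\[
\cH(s)+\frac12N(s)\le H_0+\frac14Y(t)+C\delta+C\int_0^tY\,d\tau .
\]
Take the essential supremum in $s$ and apply Gr\"onwall's lemma. This gives $Y(T)\le C(H_0+\delta)$, and then the same bound for $N(T)$. \qed

\subsubsection{Proof of Corollary \ref{cor}}
(i) Since $M$ has a Gaussian moment that is bounded uniformly in time, the weighted Pinsker inequality \cite{BV} gives
\[
\iint(1+|v|^2)|F-M|\le C\big(\sqrt{H(F|M)}+H(F|M)\big)\le C\sqrt{\delta_*}.
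\]
Together with $|m|\le C\delta_*$, this bounds $F-M$ and $E-\bar E$. If $(F,m)$ is replaced by $(M,0)$ in the definition of $W$, the result is $\bar W$, because $\int M\,\cT(v\cdot U)\,dv=\theta\nabla\cdot(\br U)$. The integrands in that definition grow at most quadratically in $v$, so $|W-\bar W|\le C\sqrt{\delta_*}$. The bounds involving $Q$ follow from its definition and \eqref{gibbs}.

(ii) For constant $\theta$, \eqref{Rth} reads $\theta R(0,t)=W(t)+[\theta\log Z]_0^t$, which is continuous in $t$. Lemma \ref{L:rel} gives $R(0,t)\ge-H_0$, and \eqref{Rest} gives $R(0,t)\le C\delta_*$.

(iii) Let $S_*>0$ be the increase of $S$ on the first stage. Then $S$ decreases by $S_*$ on the third stage, and \eqref{gibbs} gives $-\bar W(T)=(\theta_h-\theta_c)S_*$. By (i), $Q_h=\theta_hS_*+O(\sqrt{\delta_*})$ and $W(T)=\bar W(T)+O(\sqrt{\delta_*})$. \qed

\section{Hydrodynamic limits in an insulated vessel}\label{sec:fl}

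In this section we prove Theorem \ref{T:fluid}. A solution $w$ of \eqref{fluid} satisfies the assumptions of Lemma \ref{L:R}, with $f=0$. Set
\[
\cH_w:=\cH-\ell_w=H(F|M_w)+\frac{|m|}{2\theta},\qquad H_{w,0}:=H(F_0|M_w(0)),\qquad Y_w(t):=\esssup_{[0,t]}\cH_w .
\]
As before, $H(F(s)|M_w(s))\le Y_w(t)$ for every $s\le t$.

\subsection{Euler limit}
We first treat the pressure. Let $\tilde\pi=\pi/(\br\theta)$. Since $\sqrt\theta\,\xi\cdot\nabla\tilde\pi=\cT\tilde\pi-\e D_t\tilde\pi$, Definition \ref{def} (iii) gives
\[
\e\int_0^t\!\iint F\,\frac{\xi\cdot\nabla\pi}{\br\sqrt\theta}=\e^2\Big(\Big[\int\rho\tilde\pi\,dx\Big]_0^t-\int_0^t\!\int\rho D_t\tilde\pi\,dxds\Big).
\]
The right side vanishes if $\rho$ is replaced by $\br$. By Pinsker's inequality it is thus $O(\e^2\sqrt{Y_w(t)})$. Lemmas \ref{L:rel} and \ref{L:R} now give, for a.e.\ $t$,
\begin{equation}\label{fl}
\cH_w(t)+N(t)\le H_{w,0}+C\e^2\sqrt{Y_w(t)}+C\int_0^t\cH_w
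-\int_0^t\!\iint F\Big(A:\bS+\frac{2\e\mu}{\br\sqrt\theta}\,\xi\cdot(\nabla\cdot\bS)\Big).
\end{equation}
By Lemma \ref{L:pt} (ii) and Young's inequality,
\begin{equation}\label{stress}
\Big|\iint FA:\bS\Big|\le C\cH_w+\frac\cD{2\e\kappa}+C\e\kappa .
\end{equation}
For $\mu=0$, Gr\"onwall's lemma yields $Y_w(T)\le C(H_{w,0}+\e\kappa+\e^4)$. This proves Theorem \ref{T:fluid} (i).

\subsection{Navier-Stokes limit}
Let $L$ be the nonnegative linearized collision operator at the standard Gaussian. For a function $\chi$ on $(0,\infty)$, put $\|\chi\|_\lambda^2:=\langle(1+|\xi|)^\lambda\chi(|\xi|)^2|A|^2\rangle$. The equation $L\hat A=A$ has a solution of the form $\hat A=\hat\chi(|\xi|)A$ with $\|\hat\chi\|_\lambda<\infty$, see \cite{DeG,SRb}. The viscosity constant is
\begin{equation}\label{mu}
\mu_1:=\tfrac1{10}\langle\hat A:A\rangle,\qquad\text{so that}\quad
\langle A_{kl}\hat A_{ij}\rangle=\mu_1\big(\delta_{ki}\delta_{lj}+\delta_{kj}\delta_{li}-\tfrac23\delta_{kl}\delta_{ij}\big).
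\end{equation}
We regard
\[
\varphi_\chi:=\br^{-1}\theta^{-\lambda/2}\chi(|\xi|)\,A:\bS,\qquad\psi_\chi:=\sqrt\theta\,\xi\cdot\nabla\varphi_\chi,\qquad a:=\varphi_{\hat\chi}
\]
as functions of $(t,x,\xi)$, with the gradient taken at fixed $\xi$. By scaling and \eqref{mu},
\begin{equation}\label{a}
\frac14\dd{\Delta a\,\Delta\phi}=\int M_w(A:\bS)\phi\,dv,\qquad\Pi\psi_{\hat\chi}=\frac{2\mu}{\br\sqrt\theta}\,\xi\cdot(\nabla\cdot\bS)
\end{equation}
for all $\phi\in L^2((1+|\xi|)^\lambda M_wdv)$. We recover the viscous term by completing a square in the dissipation, as in \cite{BGL,GLS}. Recall that $\kappa=\e$.

\smallskip\noindent$\bullet$ (Step A: Preliminary bounds) By \eqref{mom}, the term with $\mu$ in \eqref{fl} is $O(\e\sqrt{Y_w})$. With \eqref{stress} and Gr\"onwall's lemma, this gives $Y_w(T)+N(T)\le C\e^2$. Using Lemma \ref{L:pt} (i), we conclude that
\begin{equation}\label{apr}
Y_w(T)\le C\e^2,\quad\int_0^T\cD\le C\e^4,\quad\int_0^T\!\!\int_\Omega D^{3/4}\le C\e^3,\quad\int_0^T\!\!\int_\Omega\mathfrak g\le C\e^2 .
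\end{equation}

\noindent$\bullet$ (Step B: The stress) We have $\dd{(gg_*)^2}^{1/2}\le C\mathfrak g$. By \eqref{a} and \eqref{rg},
\[
\int FA:\bS\,dv=\frac12\dd{\Delta g\,\Delta a}+O(\mathfrak g)=\frac12\dd{r\Delta a}+O(\fh+D^{3/4}).
\]
Furthermore $-r^2/\e^2\le r\Delta a+\e^2(\Delta a)^2/4$. Hence
\[
-\int FA:\bS\,dv-\frac D{\e^2}\le\frac12\dd{r\Delta a}+\e^2\int M_w\,a\,A:\bS\,dv+C(\fh+D^{3/4}).
\]
Define the linear functional
\[
I_t[\chi]:=\int_0^t\!\int_\Omega\Big(\frac12\dd{r\Delta\varphi_\chi}+\e^2\int M_w\varphi_\chi A:\bS\,dv-\e\int F\,\Pi\psi_\chi\,dv\Big)dxds .
\]
Then \eqref{fl}, \eqref{a} and \eqref{apr} give
\begin{equation}\label{fl2}
\cH_w(t)\le H_{w,0}+I_t[\hat\chi]+C\e^3+C\int_0^t\cH_w\,ds .
\end{equation}

\noindent$\bullet$ (Step C: Estimate for $I_t$) Since $\psi_\chi$ is odd in $\xi$, we have $\Pi\psi_\chi=\xi\cdot y$ with $\|y\|_\infty\le C\|\chi\|_\lambda$. By \eqref{mom}, \eqref{apr} and the Cauchy-Schwarz inequality,
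\begin{equation}\label{cont}
|I_t[\chi]|\le C\e^2\|\chi\|_\lambda .
\end{equation}
Now let $\chi\in C_c^\infty((0,\infty))$. We apply \eqref{green}, multiplied by $\e$, with $G=M_w$ and $\varphi=\varphi_\chi$. Since $w\cdot n=U\cdot n$, the map $\cR$ acts as $\xi\mapsto\xi-2(\xi\cdot n)n$. It preserves $M_w$, and it preserves $A:\bS=\xi\cdot\bS\xi$ because $\bS n$ is parallel to $n$. So the wall term vanishes.

We have $|\beta|+|\beta-z\beta'+1|\le C|g|$ and $\iint M_w|g|\le C\e$. With constants depending on $\chi$, the other terms are as follows.
\begin{itemize}
\item[--] The terms at times $0$ and $t$ are $O(\e^3)$.
\item[--] Since $\cT\varphi_\chi=\psi_\chi+O(\e)$, we get from \eqref{beta}, Lemma \ref{L:pt} (ii) and \eqref{apr} that
\[
\e\int_0^t\!\iint M_w\beta(z)\cT\varphi_\chi=\e\int_0^t\!\iint F\,\Pi\psi_\chi+O(\e^3).
\]
\item[--] By \eqref{TM}, the term with $\cT\log M_w$ equals $-\e^2\int_0^t\iint M_w\varphi_\chi A:\bS+O(\e^3)$.
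\item[--] By Lemma \ref{L:pt} (iii) and \eqref{apr}, the collision term equals $-\frac12\int_0^t\int_\Omega\dd{r\Delta\varphi_\chi}+O(\e^3)$.
\end{itemize}
Thus $|I_t[\chi]|\le C_\chi\e^3$. Such $\chi$ are dense for $\|\cdot\|_\lambda$, so \eqref{cont} gives $\sup_t|I_t[\hat\chi]|=o(\e^2)$. Gr\"onwall's lemma applied to \eqref{fl2} yields $Y_w(T)=o(\e^2)$, which proves Theorem \ref{T:fluid} (ii). \qed

\section{Global existence of renormalized solutions}\label{sec:ex}

Here $\e$ and $\kappa$ are fixed, and constants may depend on them and on $F_0$. Let $\mathcal O=\{(t,x):0<t<T,\ x\in\Omega(t)\}$. We use three standard facts.
\begin{itemize}
\item[(F1)] \emph{Traces} \cite{BP,ABL}. The field $\cT$ is smooth and divergence free. Suppose that $u$ and $\cT u$ are integrable on bounded subsets of $\mathcal O\times\R^3$. Then $u$ is absolutely continuous along a.e.\ characteristic segment, up to its endpoints. This defines $\gamma u$, and $u(t)$ for every $t$. The chain rule holds along these segments, and Green's formula holds for bounded $u$ with bounded support.
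\item[(F2)] \emph{Averaging} \cite{GLPS,Lio}. Suppose that $u_k$ is bounded in $L^\infty$ and that $(\e\pa_t+v\cdot\nabla)u_k=a_k+\nabla_v\cdot b_k$, with $a_k$ and $b_k$ weakly relatively compact in $L^1_{loc}(\mathcal O\times\R^3)$. Then $\int u_k\phi\,dv$ is relatively compact in $L^1_{loc}(\mathcal O)$ for every $\phi\in C_c^\infty(\R^3)$.
\item[(F3)] \emph{Biting lemma} \cite{BaM}. On a finite measure space, every sequence bounded in $L^1$ has a subsequence that converges weakly in $L^1(\Gamma_l)$ for each $l$, where the sets $\Gamma_l$ increase to a set of full measure.
\end{itemize}

\subsection{Regularized problem}
In this section $\xi=(v-\e U)/\sqrt\theta$. For $k\in\mathbb N$, let $\cC_k$ be the collision operator with kernel
\[
B_k:=\frac{B\,\mathbf 1_{\{|v|^2+|v_*|^2\le k\}}}{1+\rho/k},
\]
and let $F_{0,k}=\min\{F_0,k\}\mathbf 1_{\{|v|\le k\}}$. Set $M_{b,k}=c_kM_b\mathbf 1_{\{|\xi|^2\le k\}}$, where $c_k\to1$ normalizes the flux to one. We replace \eqref{bc} by
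\begin{equation}\label{bck}
\gamma_-F=\big(1-\alpha\mathbf 1_{\{|\xi|^2\le k\}}\big)\gamma_+F\circ\cR+\alpha j_kM_{b,k},\qquad j_k:=\int_{v_n>0,\,|\xi|^2\le k}\gamma_+F\,v_n\,dv .
\end{equation}
This wall operator is positive and conserves the mass flux.

\begin{lemma}\label{L:app1}
The equation $\cT F_k=\kappa^{-1}\cC_k(F_k)$, with \eqref{bck} and initial value $F_{0,k}$, has a bounded nonnegative solution with bounded support.
\end{lemma}

\begin{proof}
Let $y=1+|v-\e U|^2$, and choose $C_0$ with $|\cT y|\le\e C_0y$. The set $\mathcal V=\{y\le L_0e^{C_0t}\}$ is invariant under the forward flow and under $\cR$. For large $L_0$ it contains the supports of $F_{0,k}$, $M_{b,k}$ and $\cC_k(\cdot)$. The function $G_k=\exp(-\min\{|\xi|^2,k\}/2)$ satisfies \eqref{bck}, is bounded above and below, and has bounded $\cT\log G_k$.

First consider the linear problem $(\cT+\Lambda)F=J$ with \eqref{bck} and initial value $F_{0,k}$. Here $\Lambda\ge0$, and $J\ge0$ is bounded and supported in $\mathcal V$. Starting from zero, solve repeatedly along characteristics, taking the incoming data from the previous iterate through \eqref{bck}. The iterates increase and are supported in $\mathcal V$. Comparison with a time-dependent multiple of $G_k$ bounds them by $C_k(1+\int_0^t\|J\|_\infty ds)$. Their limit solves the problem. Green's formula for the absolute value of the difference of two solutions has a nonnegative wall term, so
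\[
\|(F-\tilde F)(t)\|_{L^1}\le\e^{-1}\int_0^t\|J-\tilde J\|_{L^1}ds .
\]

The operator $\cC_k$ is Lipschitz on $L^1_+$, and its loss frequency is bounded. Moreover $\|\cC_k^+(F)\|_\infty\le C_k\|F\|_\infty$. To see this, bound one factor by $\|F\|_\infty$ and integrate the other, using whichever of $v_*\mapsto v'$ and $v_*\mapsto v'_*$ has Jacobian at least $1/8$. For large $\Lambda$, the iteration
\[
(\cT+\Lambda)F^{l+1}=\kappa^{-1}\cC_k(F^l)+\Lambda F^l,\qquad F^0=0,
\]
has nonnegative sources. By the two linear estimates, it is uniformly bounded and Cauchy in $C([0,T];L^1)$. Its limit is the required solution.
\end{proof}

Define $\cA_k,W_k,Q_k$ from $(F_k,0)$ as in the introduction. Let $\cD_k$ be the entropy production with kernel $B_k$, and put
\[
J_k:=\gamma_+F_k\mathbf 1_{\{|\xi|^2\le k\}},\qquad\cE_k:=\int_{\pa\Omega}\alpha\int_{v_n>0}J_k\log\frac{J_k}{j_kM_{b,k}}\,v_n\,dvd\sigma .
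\]
Let $N_k$ be the corresponding total dissipation.

\begin{lemma}\label{L:app2}
With these quantities, $(F_k,0)$ satisfies {\rm(iii)--(v)} of Definition \ref{def}. Moreover, uniformly in $k$,
\begin{equation}\label{unif}
\sup_{[0,T]}\iint F_k(1+|v|^2+|\log F_k|)+N_k(T)+\int_0^T\!\!\int_{\pa\Omega}\alpha j_k\,d\sigma dt\le C .
\end{equation}
\end{lemma}

\begin{proof}
Apply Green's formula to $F_k$ multiplied by collision invariants. The mass flux vanishes, which gives (iii). We also find
\[
\cA_k[w](s,t)=-\int_s^t\!\int_{\pa\Omega\times\R^3}\gamma F_k\,(v\cdot w)\,v_n,\qquad
Q_k'=-\frac1\e\int_{\pa\Omega\times\R^3}\gamma F_k\frac{|v-\e U|^2}2\,v_n .
\]
Where $\alpha=0$, the trace is invariant under $\cR$. This gives (iv) and the first part of (v).

Next apply Green's formula to $(F_k+a)\log(F_k+a)-a\log a$, and let $a\downarrow0$. The term $\cC_k^+\log(F_k+a)$ converges monotonically and all other terms converge boundedly. Thus $\cC_k^\pm\log F_k$ are integrable, and
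\[
\frac d{dt}\iint F_k\log F_k+\frac{\cD_k}{\e\kappa}+\frac1\e\int_{\pa\Omega\times\R^3}\gamma F_k\log\frac{\gamma F_k}{M_b}\,v_n=-\frac{Q_k'}\theta .
\]
In the wall integral, the contributions from $|\xi|^2>k$ cancel. On $|\xi|^2\le k$ we may replace $M_b$ by $M_{b,k}$. With $z=\gamma F_k/M_{b,k}$, convexity gives
\[
z_-\log z_-\le(1-\alpha)(z_+\log z_+)\circ\cR+\alpha j_k\log j_k .
\]
The wall integral is therefore at least $\cE_k$, and \eqref{clausius} follows.

Let $K_k=\frac12\iint F_k|\xi|^2$. Green's formula gives $K_k'\le Q_k'/\theta+C(1+K_k)$. Add this to the entropy inequality and use the elementary bound
\[
K_k+\iint F_k|\log F_k|\le C\Big(K_k+\iint F_k\log F_k+C\Big).
\]
Gr\"onwall's lemma then controls the first two terms of \eqref{unif}. Finally, extend $n$ smoothly and test the equation with $(v-\e U)\cdot n$. This bounds $\int_0^T\int_{\pa\Omega\times\R^3}\gamma F_k\,v_n^2$, and the last term of \eqref{unif} is controlled because $\gamma_-F_k\ge\alpha j_kM_{b,k}$.
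\end{proof}

\subsection{Proof of Theorem \ref{T:ex}}
We extract subsequences without relabeling. By \eqref{unif}, $F_k\rightharpoonup F$ in $L^1(\mathcal O\times\R^3)$. For $l\in\mathbb N$, let $\beta_l(y)=y/(1+y/l)$. Then $\|F_k(t)-\beta_l(F_k(t))\|_{L^1}\to0$ as $l\to\infty$, uniformly in $k$ and $t$.

\smallskip\noindent$\bullet$ (Step A: Collision terms) Write $\cC_k^-(F_k)=\nu_kF_k$ and $\cC^-(F)=\nu F$. By \eqref{unif}, $\nu_k$ is equi-integrable on bounded sets. For every $a>1$,
\begin{equation}\label{gain}
\cC_k^+(F_k)\le a\,\cC_k^-(F_k)+\frac{d_k}{\log a},\qquad
d_k:=\int B_k(F_k'F_{k*}'-F_kF_{k*})\log\frac{F_k'F_{k*}'}{F_kF_{k*}}\,dv_*d\omega,
\end{equation}
and $d_k$ is bounded in $L^1$. Hence $\beta_l'(F_k)\cC_k^\pm(F_k)$ converge weakly in $L^1$ on bounded sets, to limits $P_l^\pm$. Apply (F2) to $\beta_l(F_k)$ and let $l\to\infty$. It follows that velocity averages of $F_k$ converge in $L^1(\mathcal O)$. In particular $\rho_k\to\rho$ a.e., and $\nu_k\to\nu$ in $L^1$ on bounded sets.

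The functions $F_kF_{k*}/(1+\rho_k)$ have bounded entropy and bounded second moments on $\mathcal O\times\R^6$. They therefore converge weakly in $L^1$ with the weight $1+|v|+|v_*|$. Testing with product functions identifies the limit as $FF_*/(1+\rho)$. The collision map preserves measure, so
\begin{equation}\label{coll}
\frac{\cC_k^\pm(F_k)}{1+\rho_k}\rightharpoonup\frac{\cC^\pm(F)}{1+\rho}\quad\text{in }L^1(\mathcal O\times\R^3).
\end{equation}
The sequences in \eqref{coll} are equi-integrable, and $\beta'_l(F_k)\to1$ in measure as $l\to\infty$, uniformly in $k$. Thus $P_l^\pm\uparrow\cC^\pm(F)$ a.e. On sets where $\rho$ is bounded and $\rho_k\to\rho$ uniformly, we also have $F_kF_{k*}\rightharpoonup FF_*$. By Egorov's theorem and the convexity of $(x-y)\log(x/y)$,
\begin{equation}\label{lscD}
\int_0^t\cD\le\liminf_k\int_0^t\cD_k .
\end{equation}

\noindent$\bullet$ (Step B: The equation and the traces) Let $u_l$ be the weak-$*$ limit of $\beta_l(F_k)$. Then $u_l\uparrow F$ and $\kappa\cT u_l=P_l^+-P_l^-$. Passing to the limit in Green's formula shows that $\beta_l(\gamma F_k)$ converges weakly-$*$ to $\gamma u_l$, and $\beta_l(F_k(t))$ to $u_l(t)$ for every $t$.

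Let $d\in L^1$ be the absolutely continuous part of the limit of the measures $d_k/\log2$. From $y\beta_l'(y)\le\beta_l(y)$ and \eqref{gain}, we get $P_l^-\le\nu u_l$ and $P_l^+\le2\nu u_l+d$. Hence $\kappa|\cT\log(1+u_l)|\le3\nu+d$. By dominated convergence,
\[
\kappa\,\cT\log(1+F)=\frac{\cC(F)}{1+F},\qquad\frac{\cC^\pm(F)}{1+F}\le2\nu+d ,
\]
and $\log(1+u_l)\to\log(1+F)$ in $W^{1,1}$ along a.e.\ characteristic segment. Therefore $\gamma u_l\uparrow\gamma F$, and $u_l(t)\uparrow F(t)$ for every $t$. In particular $F_k(t)\rightharpoonup F(t)$ in $L^1$ for every $t$.

Continuity along characteristics, together with the equi-integrability given by \eqref{unif}, shows that $F\in C([0,T];L^1)$. This proves (i) of Definition \ref{def}, and \eqref{green} follows from (F1). We also record the following consequence of $\gamma u_l\uparrow\gamma F$: on any bounded set on which $\gamma F_k$ is equi-integrable for the measure $|v_n|\,dvd\sigma dt$, it converges weakly to $\gamma F$.

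\smallskip\noindent$\bullet$ (Step C: The boundary condition) This step follows \cite{Mis}. On $\{\alpha=0\}$, the functions $\beta_l(\gamma F_k)$ are invariant under $\cR$, and hence so is $\gamma F$. By \eqref{unif} and (F3), there are increasing sets $\Gamma_l\subset\{\alpha\ge1/l\}$, exhausting $\{\alpha>0\}$ up to a null set, on which $j_k$ converges weakly in $L^1$. For $a>1$,
\[
J_k\le a\,j_kM_{b,k}+\frac{J_k}{\log a}\log^+\frac{J_k}{j_kM_{b,k}} .
\]
The bound on $\int\cE_k$ thus makes $J_k$ weakly relatively compact in $L^1(\Gamma_l\times\{v_n>0\};v_n\,dvd\sigma dt)$. By Step B its limit is $\gamma_+F$, and so $j_k\rightharpoonup j$ on $\Gamma_l$. By \eqref{bck}, $\gamma_-F_k$ is then equi-integrable on $\Gamma_l$ for bounded velocities, and the limit of \eqref{bck} is \eqref{bc}. Since $c_k\to1$ and $(x,y)\mapsto x\log(x/y)-x+y$ is convex and nonnegative, letting $k\to\infty$ and then $l\to\infty$ gives
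\begin{equation}\label{lscE}
\int_0^t\cE\le\liminf_k\int_0^t\cE_k .
\end{equation}

\noindent$\bullet$ (Step D: Balance laws) By \eqref{unif}, $\int F_k\,v\otimes v\,dv$ converges weakly-$*$, as a bounded family of measures indexed by time, to $\int F\,v\otimes v\,dv+m$. Truncating in $v$ shows that $m\ge0$. Moments of order at most one converge weakly at every time. Hence $\cA_k[w](s,t)\to\cA[w](s,t)$ for all $s,t$, and (iii) and (iv) hold in the limit.

Moreover $W_k\to W$ pointwise and boundedly, so $Q_k\to Q$ weakly-$*$ in $L^\infty(0,T)$. Thus $Q$ is constant on intervals where $\alpha\equiv0$. Finally, integrate the inequality \eqref{clausius} for $F_k$ against a nonnegative function of time. Weak lower semicontinuity of the entropy, \eqref{lscD}, \eqref{lscE} and Fatou's lemma give \eqref{clausius} for $(F,m)$ at a.e.\ time. \qed

\begin{thebibliography}{99}
\bibitem{AC} L. Arkeryd and C. Cercignani, A global existence theorem for the initial-boundary-value problem for the Boltzmann equation when the boundaries are not isothermal, Arch. Ration. Mech. Anal. 125 (1993).
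\end{thebibliography}

\end{document}
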